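\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\srank}{\mathrm{rank}_{\pm}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{A Lower Bound Beyond $\sqrt{N}$ for the Sign-Rank of an Explicit Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study lower bounds on the sign-rank of explicit matrices. Forster~\cite{F02} proved that $N\times N$ Hadamard matrices have sign-rank at least $\sqrt N$, and his spectral bound cannot give more for any matrix. We show that the matrix of Bourgain's two-source extractor has sign-rank $\tilde\Omega(N^{1/2+1/272})$. To our knowledge, this is the first explicit square matrix whose sign-rank exceeds $\sqrt N$ by a polynomial factor. For matrices with $N$ columns and polynomially many rows, we obtain explicit examples of sign-rank $N^{1-\varepsilon}$ for every constant $\varepsilon>0$.
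\end{abstract}

\section{Introduction}

The \emph{sign-rank} of a matrix $M\in\{-1,1\}^{m\times N}$ is the least rank of a real matrix with the same signs:
\[
\srank(M)\;=\;\min\bigl\{\,\mathrm{rank}(L)\;:\;M_{xy}L_{xy}>0\text{ for all }x,y\,\bigr\}.
\]
It is the smallest dimension in which $M$ can be realized by points and homogeneous halfspaces. Paturi and Simon~\cite{PS86} showed that $\log_2\srank(M)$ equals the unbounded-error communication complexity of $M$, up to an additive constant. Sign-rank also lower bounds the size of depth-two threshold circuits with small weights at the bottom level~\cite{FKL01}.

For random matrices the answer has long been known. Alon, Frankl and R\"odl~\cite{AFR85} proved by counting that almost every $N\times N$ sign matrix has sign-rank $\Omega(N)$. Explicit matrices are much harder to handle, and no superlogarithmic bound was available until Forster~\cite{F02} proved that
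\begin{equation}\label{eq:forster}
\srank(M)\;\ge\;\frac{\sqrt{mN}}{\|M\|},
\end{equation}
where $\|M\|$ is the operator norm. This gives $\sqrt N$ for an $N\times N$ Hadamard matrix, and hence a communication lower bound of $n/2$ for the inner product of two $n$-bit strings.

Every sign matrix has $\|M\|\ge\sqrt{\max\{m,N\}}$. So (\ref{eq:forster}) never exceeds $\sqrt N$, however many rows there are. Alon, Moran and Yehudayoff~\cite{AMY16} raised the problem of finding explicit $N\times N$ matrices whose sign-rank is significantly larger than $\sqrt N$. We are not aware of any earlier polynomial improvement.

\subsection{Our Results}

Our main result gives such a matrix. For an odd prime $p$, let $M^{(p)}$ be the matrix with rows and columns indexed by $\{1,\dots,p-1\}$ and entries
\begin{equation}\label{eq:matrix}
M^{(p)}_{xy}\;=\;\begin{cases}+1&\text{if }\;(xy+x^2y^2)\bmod p\;<\;p/2,\\ -1&\text{otherwise.}\end{cases}
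\end{equation}
This is the two-source extractor of Bourgain~\cite{B05}. Given $p$, each entry can be computed in time $\mathrm{polylog}(p)$.

\begin{theorem}\label{thm:main}
For every odd prime $p$ and $N=p-1$, we have $\srank(M^{(p)})=\Omega\bigl(N^{1/2+1/272}/\log^2N\bigr)$.
\end{theorem}

Bertrand's postulate and padding extend the bound to every $N$. In terms of communication, Theorem~\ref{thm:main} gives a function of two $n$-bit inputs whose unbounded-error complexity is at least $0.503\,n$ for large $n$.

Our second result shows that with polynomially many rows one can come close to the trivial upper bound of $N$.

\begin{theorem}\label{thm:rect}
Let $M\in\{-1,1\}^{m\times N}$ and $1\le k\le N/2$. Suppose that any $2k$ entries of a uniformly random row of $M$ are independent and unbiased. Then $\srank(M)\ge N^{1-1/(k+1)}/k$. In particular, this holds for an explicit matrix with $N=2^n-1$ columns and $(N+1)^k$ rows.
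\end{theorem}

The case $k=1$ is Forster's bound for Hadamard matrices. We stress that Theorem~\ref{thm:main} passes the square-root barrier but does not reach the linear sign-rank of random matrices. An explicit \emph{square} matrix of sign-rank $N^{1-o(1)}$ remains out of reach, and Remark~\ref{rem:limit} describes how far our method can go.

\subsection{Related Work}

\textbf{Lower bounds on sign-rank.} Forster's inequality has been extended in several ways~\cite{FKL01,RS10}. Most notably, Razborov and Sherstov~\cite{RS10} combined it with dual polynomials to prove exponential lower bounds for functions in $\mathsf{AC}^0$. These extensions apply to many more matrices, but they do not improve on the bound for Hadamard matrices. Hatami, Hatami, Pires, Tao and Zhao~\cite{HHP22} survey the standard methods and prove limitations on them.

\textbf{The Forster transform.} The change of basis behind (\ref{eq:forster}) has other uses. Dvir, Saraf and Wigderson~\cite{DSW14} used it to show that a real locally correctable code of large dimension must be geometrically clustered. Padaki, Singal and Waingarten~\cite{PSW26} used it to prove that, in any low-dimensional real configuration indexed by the hypercube, a small random Hamming ball spans a far-away vector with constant probability. From this they derived a near-optimal streaming lower bound for Euclidean diameter. Our proof also uses this transform.

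\textbf{Other square-root barriers.} Spectral arguments stop at $\sqrt N$ for two-source extractors and for restricted isometries as well. Both barriers were passed, by small polynomial factors, using additive combinatorics~\cite{B05,BDF11}. Extractors for far smaller entropy are now known~\cite{CZ19}, but our argument needs error $N^{-\Omega(1)}$, which that construction does not provide. Our contribution is the reduction from sign-rank to extraction, Lemma~\ref{lem:main}. The analysis of the extractor follows~\cite{B05} and uses the incidence bound of Stevens and de Zeeuw~\cite{SdZ17}.

\subsection{Technical Overview}

Let $M$ be an $N\times N$ matrix of sign-rank $r$ with $\|M\|\approx\sqrt N$. After a Forster transform, $M$ is the sign pattern of a matrix $L_{xy}=\langle u_x,v_y\rangle$. Here the $u_x\in\R^r$ are unit vectors, and the $v_y$ have equal lengths and satisfy $\sum_yv_yv_y^{\intercal}=I$. Each row of $L$ then has $\ell_2$-norm $1$ and entries of size at most $\sqrt{r/N}$, so its $\ell_1$-norm is at least $\sqrt{N/r}$. Pairing $L$ with $M$ shows that the average $\ell_1$-norm of a row is at most about $\sqrt r$. Comparing the two estimates gives $r\gtrsim\sqrt N$.

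If $r$ is close to $\sqrt N$, both estimates are nearly tight, and a typical row of $L$ is concentrated on about $\sqrt N$ coordinates. The simplest way for this to happen is that the $v_y$ form $r$ nearly orthogonal clusters and each $u_x$ points towards one of them. Then $M$ contains a rank-one block of side about $N/r$. The Sylvester--Hadamard matrix has many blocks of side $\sqrt N$, but Bourgain's extractor has none.

The difficulty is that for $r=N^{1/2+c}$ the estimates are tight only up to polynomial factors. The correlations involved may be polynomially small, and the vectors need not form clusters. We use the following substitute.
\begin{quote}
\textbf{Balls in Isotropic Position.} For a column $z$, consider the ball of all columns $y$ for which $|\langle v_y,v_z\rangle|$ is above a threshold. Isotropy forces this ball to be small. Nevertheless, against any concentrated row, $v_z$ is well approximated by a combination of the vectors in its ball.
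\end{quote}

\textbf{Comparison to~\cite{PSW26}.} The proof in~\cite{PSW26} applies a Forster transform to create a margin on average. It then pairs the resulting matrix with a dual matrix of small operator norm, designed around the balls of the problem. Our proof has two similar steps. In~\cite{PSW26} the balls are Hamming balls, the matrix vanishes on them, and this leaves the dual matrix free there. In our setting no entry vanishes and no balls are given. We take the balls from the transformed vectors themselves. Our freedom is a different one: since every sign of $L$ is known, we may multiply $M$ entrywise by any non-negative weights. The resulting dual matrix is supported on one ball and depends on $L$.

\paragraph{From a Ball to a Submatrix.} We choose a column $z$ and a set $X$ of about $r$ concentrated rows that are large at $z$. The ball $Y$ around $z$ has about $r^3/N$ elements. For $x\in X$, the entry $L_{xz}$ is approximately $\sum_{y\in Y}L_{xy}\langle v_y,v_z\rangle$, so the entries of $L$ in $X\times Y$ are large on average. We pair $L$ with the dual matrix
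\[
W_{xy}\;=\;|L_{xz}|\cdot M_{xy}\cdot|\langle v_y,v_z\rangle|\qquad(x\in X,\ y\in Y).
\]
No cancellation occurs, because $W$ and $L$ have the same signs. The weights in $W$ are a row factor times a column factor, so the pairing is controlled by the norm of the submatrix $M_{X,Y}$. The conclusion is that $\|M_{X,Y}\|\ge N/(4r)$.

\paragraph{Ruling Out the Submatrix.} When $r$ is near $\sqrt N$, the three quantities $|X|$, $|Y|$ and $N/r$ are all near $\sqrt N$. Hence any polynomial saving over the trivial bound for submatrices of side about $\sqrt N$ gives a polynomial improvement in sign-rank. For $M^{(p)}$ we obtain a saving of $N^{1/108}$, from H\"older's inequality and a bound on the additive energy of subsets of a parabola.

\section{Preliminaries}

For a matrix $A$, we write $A_x$ for its row $x$ and $A_{X,Y}$ for its submatrix on rows $X$ and columns $Y$. All constants hidden by asymptotic notation are absolute. We use the duality between the trace norm and the operator norm in the following form.

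\begin{fact}\label{fact:dual}
For every real matrix $A$ and all vectors $a_x,b_y\in\R^r$,
\[
\sum_{x,y}A_{xy}\langle a_x,b_y\rangle\;\le\;\|A\|\Bigl(\sum_x\|a_x\|_2^2\Bigr)^{1/2}\Bigl(\sum_y\|b_y\|_2^2\Bigr)^{1/2}.
\]
\end{fact}

This follows by applying the definition of $\|A\|$ to each of the $r$ coordinates and then using Cauchy--Schwarz.

\begin{lemma}[Forster transform, Theorem~4.1 of~\cite{F02}]\label{lem:forster}
Let $b_1,\dots,b_N\in\R^r$ be distinct, with $N\ge r$, and suppose that any $r$ of them are linearly independent. Then there is an invertible $r\times r$ matrix $T$ such that
\[
\sum_{y=1}^N\frac{(Tb_y)(Tb_y)^{\intercal}}{\|Tb_y\|_2^2}\;=\;\frac Nr\cdot I.
\]
\end{lemma}

\begin{lemma}[Isotropic realization]\label{lem:iso}
Let $M\in\{-1,1\}^{m\times N}$ have sign-rank $r$, and let $\rho=r/N$. There are vectors $u_x,v_y\in\R^r$ with $\|u_x\|_2^2=1$ and $\|v_y\|_2^2=\rho$ such that $L_{xy}=\langle u_x,v_y\rangle$ and $P_{yz}=\langle v_y,v_z\rangle$ satisfy, for all $x,y,z$:
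\begin{enumerate}
\item[(i)] $M_{xy}L_{xy}=|L_{xy}|>0$;
\item[(ii)] $\sum_yL_{xy}^2=1$, $\;\sum_yP_{yz}^2=\rho$, and $|P_{yz}|\le\rho$;
\item[(iii)] $L_{xz}=\sum_yL_{xy}P_{yz}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a_x,b_y\in\R^r$ with $M_{xy}\langle a_x,b_y\rangle>0$. The inequalities are strict, so after a small perturbation the $b_y$ satisfy the hypothesis of Lemma~\ref{lem:forster}. With $T$ as in that lemma, let
\[
u_x=\frac{T^{-\intercal}a_x}{\|T^{-\intercal}a_x\|_2}\qquad\text{and}\qquad v_y=\sqrt\rho\cdot\frac{Tb_y}{\|Tb_y\|_2}.
\]
Each inner product is multiplied by a positive number, which gives (i). We also have $\sum_yv_yv_y^{\intercal}=I$, which gives (iii) and the two identities in (ii). The bound on $|P_{yz}|$ is Cauchy--Schwarz.
\end{proof}

\section{Square Matrices}

In this section we prove Theorem~\ref{thm:main}. The proof combines a statement about all sign matrices with two estimates for $M^{(p)}$.

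\paragraph{Small Sign-Rank Forces a Submatrix of Large Norm.} The following lemma is the main new ingredient.

\begin{lemma}[Main Lemma, proved in Section~\ref{sec:main}]\label{lem:main}
Let $M\in\{-1,1\}^{N\times N}$ have sign-rank $r$, and let $\lambda=\|M\|/\sqrt N$. There are sets $X$ of rows and $Y$ of columns with
\[
|X|\le5\lambda^2r,\qquad|Y|\le\frac{256\,\lambda^4r^3}{N},\qquad\text{and}\qquad\|M_{X,Y}\|\ge\frac{N}{4r}.
\]
\end{lemma}

\paragraph{Norms of the Hard Matrix.} We need the norm of $M^{(p)}$ to be nearly optimal, and we need a better bound for its submatrices of side close to $\sqrt p$.

\begin{lemma}[proved in Section~\ref{sec:norms}]\label{lem:norms}
The matrix $M=M^{(p)}$ satisfies:
\begin{enumerate}
\item[(a)] $\|M\|=O(\sqrt p\,\log p)$;
\item[(b)] $\|M_{X,Y}\|=O\bigl(p^{1/9}(|X||Y|)^{41/108}\log p\bigr)$ whenever $|X|,|Y|\le p^{0.55}$.
\end{enumerate}
\end{lemma}

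\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=\srank(M^{(p)})$. We may assume that $p$ is large, and that $r\le p^{0.51}$, since $0.51>1/2+1/272$. By Lemma~\ref{lem:norms}(a), we have $\lambda=O(\log p)$. The sets given by Lemma~\ref{lem:main} therefore satisfy
\[
|X|=O(r\log^2p)\qquad\text{and}\qquad|Y|=O(r^3\log^4p\,/\,p).
\]
Both sizes are at most $p^{0.55}$, so Lemma~\ref{lem:norms}(b) applies and gives
\[
\frac{p-1}{4r}\;=\;O\left(p^{1/9}\Bigl(\frac{r^4\log^6p}{p}\Bigr)^{41/108}\log p\right).
\]
Raising both sides to the power $108$ and rearranging, we get $r^{272}=\Omega(p^{137}/\log^{354}p)$. Since $137/272=1/2+1/272$ and $354/272<2$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:main}

Fix $\rho,u_x,v_y,L,P$ as in Lemma~\ref{lem:iso}, and let $\ell=\lambda\sqrt r$. We have $\ell\ge1$, because $\|M\|\ge\sqrt N$. We use two thresholds,
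\[
\theta=\frac1{4\ell}\qquad\text{and}\qquad\beta=\frac1{16\ell^2}.
\]
Call a row $x$ \emph{concentrated} if $\|L_x\|_1\le2\ell$. The first step finds one column on which several concentrated rows are large.

\begin{claim}\label{claim:column}
There are a column $z$ and a set $X$ of at most $5\ell^2$ concentrated rows such that $|L_{xz}|\ge\theta$ for every $x\in X$, and $\sum_{x\in X}L_{xz}^2\ge1/4$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:iso}(i) and Fact~\ref{fact:dual},
\[
\sum_x\|L_x\|_1\;=\;\sum_{x,y}M_{xy}\langle u_x,v_y\rangle\;\le\;\|M\|\cdot\sqrt N\cdot\sqrt r\;=\;N\ell.
\]
By Markov's inequality, at least $N/2$ rows are concentrated. In a concentrated row, the entries of absolute value less than $\theta$ have sum of squares at most $\theta\cdot2\ell=1/2$. The other entries of that row therefore have sum of squares at least $1/2$. Summing over concentrated rows and averaging over the $N$ columns, we find a column $z$ with
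\[
\sum_{\substack{x\text{ concentrated}\\|L_{xz}|\ge\theta}}L_{xz}^2\;\ge\;\frac14.
\]
Among the rows in this sum, let $X$ be an inclusion-minimal set that still contributes at least $1/4$. Minimality gives $(|X|-1)\theta^2<1/4$, so $|X|<4\ell^2+1\le5\ell^2$.
\end{proof}

The second step shows that, for these rows, the column $z$ is captured by a small ball around it.

\begin{definition}
The \emph{ball} around a column $z$ is $\calB(z,\beta)=\{y:|P_{yz}|\ge\beta\}$.
\end{definition}

\begin{claim}\label{claim:ball}
Let $z$ and $X$ be as in Claim~\ref{claim:column}, and let $Y=\calB(z,\beta)$. Then $|Y|\le256\,\rho\,\ell^4$, and every $x\in X$ satisfies
\[
\sum_{y\in Y}|L_{xy}|\,|P_{yz}|\;\ge\;\frac{|L_{xz}|}2.
\]
\end{claim}

\begin{proof}
Lemma~\ref{lem:iso}(ii) gives $|Y|\beta^2\le\rho$, which is the bound on $|Y|$. For $x\in X$, the columns outside the ball contribute
\[
\sum_{y\notin Y}|L_{xy}|\,|P_{yz}|\;\le\;\beta\,\|L_x\|_1\;\le\;2\ell\beta\;=\;\frac\theta2\;\le\;\frac{|L_{xz}|}2.
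\]
By Lemma~\ref{lem:iso}(iii), the sum over all columns is at least $|L_{xz}|$. Subtracting gives the claim.
\end{proof}

It remains to pair $L$ with the dual matrix. Let $\mu=\sum_{x\in X}L_{xz}^2$, so that $\mu\ge1/4$. Multiply the inequality of Claim~\ref{claim:ball} by $|L_{xz}|$ and sum over $x\in X$. Using $|L_{xy}|=M_{xy}\langle u_x,v_y\rangle$, we obtain
\[
\frac\mu2\;\le\;\sum_{x\in X,\;y\in Y}|L_{xz}|\,|L_{xy}|\,|P_{yz}|\;=\;\sum_{x\in X,\;y\in Y}M_{xy}\,\bigl\langle\,|L_{xz}|\,u_x,\;|P_{yz}|\,v_y\,\bigr\rangle.
\]
The vectors $|L_{xz}|u_x$ have total squared length $\mu$. The vectors $|P_{yz}|v_y$ have total squared length $\rho\sum_{y\in Y}P_{yz}^2\le\rho^2$. By Fact~\ref{fact:dual}, the right-hand side is at most $\|M_{X,Y}\|\cdot\sqrt\mu\cdot\rho$. Therefore
\[
\|M_{X,Y}\|\;\ge\;\frac{\sqrt\mu}{2\rho}\;\ge\;\frac N{4r}.
\]
Substituting $\ell^2=\lambda^2r$ and $\rho=r/N$ into the bounds on $|X|$ and $|Y|$ completes the proof. \qed

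\begin{remark}\label{rem:limit}
Suppose that a family of matrices has $\|M_{X,Y}\|\le N^{o(1)}\sqrt{|X|+|Y|}$ for all $X$ and $Y$, as random matrices do. Then Lemma~\ref{lem:main} gives $N/r\le N^{o(1)}\sqrt{r+r^3/N}$, and so $r\ge N^{3/5-o(1)}$. Better explicit extractors could thus raise the exponent in Theorem~\ref{thm:main} as far as $3/5$. The lemma cannot give more, because for $r\ge N^{3/5}$ its conclusion already holds with a single row in $X$.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:norms}}\label{sec:norms}

We identify the index set with $\F_p^{\times}$ and write $e(t)=\exp(2\pi it/p)$. Let $\psi\colon\F_p\to\{-1,1\}$ equal $1$ exactly on $\{0,\dots,(p-1)/2\}$, and expand $\psi(t)=\sum_{h\in\F_p}\hat\psi(h)e(ht)$. Then $\hat\psi(0)=1/p$, and summing a geometric series gives $|\hat\psi(h)|\le1/\min\{h,p-h\}$ for $1\le h\le p-1$. Hence
\begin{equation}\label{eq:expand}
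M^{(p)}=\sum_{h\in\F_p}\hat\psi(h)\,F^h,\qquad\text{where}\quad F^h_{xy}=e\bigl(h(xy+x^2y^2)\bigr)\quad\text{and}\quad\sum_{h\ne0}|\hat\psi(h)|=O(\log p).
\end{equation}
The term $h=0$ has norm at most $1$, and so do its submatrices. It therefore suffices to prove both bounds for each $F^h$ with $h\ne0$, without the factor $\log p$.

\paragraph{Part (a).} For a multiplicative character $\chi$ of $\F_p^\times$, substituting $t=xy$ gives
\[
(F^h\chi)(x)\;=\;\overline{\chi(x)}\sum_{t\in\F_p^\times}\chi(t)\,e\bigl(h(t+t^2)\bigr).
\]
Weil's bound for mixed character sums~\cite{W48} states that such a sum, with a quadratic polynomial in the exponent, has absolute value at most $2\sqrt p$. The characters form an orthogonal basis, and conjugation permutes them. Hence $\|F^h\|\le2\sqrt p$.

\paragraph{Part (b).} Let $\phi(x)=(x,x^2)\in\F_p^2$, so that $F^h_{xy}=e(h\,\phi(x)\cdot\phi(y))$. For $A\subseteq\F_p$, define the energy
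\[
J(A)\;=\;\#\bigl\{(a_1,\dots,a_6)\in A^6:\phi(a_1)+\phi(a_2)+\phi(a_3)=\phi(a_4)+\phi(a_5)+\phi(a_6)\bigr\}.
\]
The trivial bound is $J(A)=O(|A|^4)$. Mansfield and Mudgal~\cite{MM24} saved a factor $|A|^{1/9}$ for $|A|=O(\sqrt p)$. We need slightly larger sets, and we prove the following estimate in Appendix~\ref{sec:energy}.

\begin{lemma}\label{lem:energy}
If $A\subseteq\F_p$ has $|A|\le p^{0.55}$, then $J(A)=O(|A|^{23/6})$.
\end{lemma}

The passage from energy to bilinear sums is Bourgain's argument~\cite{B05}.

\begin{claim}\label{claim:flat}
Let $|X|,|Y|\le p^{0.55}$, and let $a_x,b_y$ be complex numbers of modulus at most $1$. Then
\[
S\;:=\;\Bigl|\sum_{x\in X,\;y\in Y}a_xb_yF^h_{xy}\Bigr|\;=\;O\bigl(p^{1/9}(|X||Y|)^{95/108}\bigr).
\]
\end{claim}

\begin{proof}
Let $H(x)=\sum_{y\in Y}b_yF^h_{xy}$, and choose $\omega_x$ of modulus $1$ with $\omega_xH(x)^3=|H(x)|^3$. For $\eta\in\F_p^2$, let
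\[
G(\eta)=\sum_{x\in X}\omega_x\,e\bigl(h\,\phi(x)\cdot\eta\bigr),\qquad R(\eta)=\#\{(y_1,y_2,y_3)\in Y^3:\phi(y_1)+\phi(y_2)+\phi(y_3)=\eta\}.
\]
We apply H\"older's inequality and then expand the cube:
\[
S^3\;\le\;|X|^2\sum_{x\in X}\omega_xH(x)^3\;\le\;|X|^2\sum_\eta R(\eta)\,|G(\eta)|.
\]
By definition, $\sum_\eta R(\eta)=|Y|^3$ and $\sum_\eta R(\eta)^2=J(Y)$. Since $h\neq0$, orthogonality of additive characters gives $\sum_\eta|G(\eta)|^6\le p^2J(X)$. Write $R\,|G|=R^{2/3}\cdot R^{1/3}\cdot|G|$ and apply H\"older's inequality with exponents $3/2$, $6$ and $6$. This yields
\[
S^3\;\le\;|X|^2\,|Y|^2\,p^{1/3}\bigl(J(X)J(Y)\bigr)^{1/6}.
\]
The claim now follows from Lemma~\ref{lem:energy}, since $2/3+23/108=95/108$.
\end{proof}

Finally, let $a$ and $b$ be unit vectors supported on $X$ and $Y$. Sort the entries of $a$ by decreasing modulus, and let $X_j$ consist of those in positions $2^j,\dots,2^{j+1}-1$. Then $|X_j|\le2^j$, and $|a_x|\le2^{-j/2}$ for $x\in X_j$. Define $Y_k$ from $b$ in the same way. Applying Claim~\ref{claim:flat} to each pair $(X_j,Y_k)$ gives
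\[
|a^{\intercal}F^hb|\;\le\;\sum_{2^j\le|X|}\ \sum_{2^k\le|Y|}2^{-(j+k)/2}\cdot O\bigl(p^{1/9}\,2^{95(j+k)/108}\bigr)\;=\;O\bigl(p^{1/9}(|X||Y|)^{41/108}\bigr).
\]
Together with (\ref{eq:expand}), this proves part (b). \qed

\section{Rectangular Matrices}

With more rows available, no extractor is needed. Forster's argument in effect uses the second moment of $Ps$ for a random row $s$ of $M$. We use a higher moment.

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Let $r=\srank(M)$, and fix $\rho,L,P$ as in Lemma~\ref{lem:iso}. Consider a row $s=M_x$ and the corresponding row $w=L_x$, both viewed as column vectors. Lemma~\ref{lem:iso}(iii) says that $w=Pw$. Since $|P_{yz}|\le\rho$, it follows that $\|w\|_\infty\le\rho\|w\|_1$. Since $P$ is symmetric,
\[
\|w\|_1\;=\;\langle s,w\rangle\;=\;\langle Ps,w\rangle\;\le\;\sum_y|w_y|\,|(Ps)_y|.
\]
Divide by $\|w\|_1$ and apply Jensen's inequality:
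\begin{equation}\label{eq:moment}
1\;\le\;\sum_y\frac{|w_y|}{\|w\|_1}\,(Ps)_y^{2k}\;\le\;\rho\sum_y(Ps)_y^{2k}.
\end{equation}
Now let $s$ be a uniformly random row. The quantity $(Ps)_y$ is a linear form in $s$ whose coefficients have sum of squares $\rho$. Its $2k$-th moment is the same as for fully independent signs, so Khintchine's inequality gives
\[
\Ex\bigl[(Ps)_y^{2k}\bigr]\;\le\;(2k-1)!!\,\rho^k\;\le\;(k\rho)^k.
\]
Averaging (\ref{eq:moment}) over the rows gives $1\le Nk^k\rho^{k+1}$. Hence $r=\rho N\ge N^{1-1/(k+1)}/k$.

For the explicit example, index the columns by $y\in\F_{2^n}^\times$ and the rows by $(a_1,\dots,a_k)\in\F_{2^n}^k$. Take the entry to be
\[
(-1)^{\Tr(a_1y+a_2y^3+\dots+a_ky^{2k-1})},
\]
where $\Tr$ is the trace to $\F_2$. By the BCH bound, any $2k$ of the vectors $(y,y^3,\dots,y^{2k-1})$ are linearly independent over $\F_2$. So any $2k$ entries of a random row are independent and unbiased, as in the standard construction of~\cite{ABI86}.
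\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:energy}}\label{sec:energy}

We reduce the energy to a count of collinear triples, and bound that count with the following theorem.

\begin{lemma}[Theorem~4 of~\cite{SdZ17}, for square grids]\label{lem:sdz}
There are constants $c,C>0$ with the following property. Let $B\subseteq\F_p$ have size $K$, and consider $n\ge K$ lines in $\F_p^2$, where $Kn\le cp^2$. Then there are at most $C(K^{5/4}n^{3/4}+n)$ incidences between these lines and $B\times B$.
\end{lemma}

\paragraph{Collinear Triples Through the Diagonal.} For $B\subseteq\F_p$, let
\[
Q(B)\;=\;\#\bigl\{(a,x,y,x',y')\in B^5:(x-a)(y-a)=(x'-a)(y'-a)\ne0\bigr\}.
\]
The next estimate is a standard kind of consequence of Lemma~\ref{lem:sdz} (compare~\cite{MPR19}). We include the proof.

\begin{claim}\label{claim:Q}
If $|B|\le p^{0.55}$, then $Q(B)=O(|B|^{11/3})$.
\end{claim}

\begin{proof}
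Let $K=|B|$. We may assume that $K$, and hence $p$, is larger than a suitable constant. In a solution, the points $(x,x')$ and $(y',y)$ differ from $(a,a)$ and lie on a common line through it. The diagonal line accounts for at most $K^3$ solutions.

For a line $\Lambda$, let $i(\Lambda)=|\Lambda\cap(B\times B)|$. Let $\calL$ be the set of lines other than the diagonal that have $i(\Lambda)\ge2$ and pass through some $(a,a)$ with $a\in B$. Each of them meets the diagonal only once, so
\[
Q(B)\;\le\;K^3+\sum_{\Lambda\in\calL}i(\Lambda)^2.
\]
Lines through a fixed point are disjoint elsewhere, so $\sum_{\Lambda\in\calL}i(\Lambda)\le2K^3$. The lines with $i(\Lambda)<K^{2/3}$ therefore contribute at most $2K^{11/3}$.

For $K^{2/3}\le k\le K$, let $n_k$ be the number of lines in $\calL$ with $i(\Lambda)\ge k$. Then $n_k\le2K^{7/3}$, so $Kn_k\le2p^{11/6}\le cp^2$. If $n_k\ge K$, Lemma~\ref{lem:sdz} gives $kn_k\le C(K^{5/4}n_k^{3/4}+n_k)$. Since $k\ge2C$, this implies $n_k=O(K^5/k^4)$. In all cases, then, $n_k=O(K+K^5/k^4)$. Summing $4k^2n_k$ over $k=2^jK^{2/3}\le K$ bounds the contribution of the remaining lines by $O(K^3+K^{11/3})$.
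\end{proof}

\paragraph{From Energy to Involutions.} Let $K=|A|$. To a triple $(a,b,c)\in A^3$ associate
\[
u=a+b-c\qquad\text{and}\qquad w=(a-u)(b-u).
\]
One checks that $a^2+b^2-c^2=u^2-2w$. As $p$ is odd, the pair $(u,w)$ and the vector $\phi(a)+\phi(b)-\phi(c)$ determine each other. Let $\nu(u,w)$ be the number of triples associated with $(u,w)$. Moving $a_3$ and $a_6$ across the equation that defines $J(A)$, we get
\[
J(A)=\sum_{u,w}\nu(u,w)^2,\qquad\text{and also}\qquad\sum_{u,w}\nu(u,w)=K^3.
\]
If $w=0$, then $u\in\{a,b\}\subseteq A$ and $\nu(u,0)\le2K$. These pairs contribute at most $4K^3$ to $J(A)$. For the other pairs we bound the third moment. The device of sending one point to infinity is familiar from incidence bounds for M\"obius maps~\cite{WW23}.

\begin{claim}\label{claim:third}
The sum of $\nu(u,w)^3$ over all pairs with $w\ne0$ and $\nu(u,w)\ge4$ is $O(K^{14/3})$.
\end{claim}

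\begin{proof}
Fix such a pair. The map $\iota(t)=u+w/(t-u)$ is an involution of $\F_p\setminus\{u\}$ with at most two fixed points. Let $D=\{t\in A\setminus\{u\}:\iota(t)\in A\}$. A triple associated with $(u,w)$ has $b=\iota(a)$ and is determined by $a$, so $|D|\ge\nu(u,w)$.

Choose $a\in D$ with $b:=\iota(a)\ne a$, and choose $x,x'\in D\setminus\{a,b\}$. There are at least $(|D|-2)^3\ge\nu(u,w)^3/8$ such choices. Let $y=\iota(x)$ and $y'=\iota(x')$, which also lie in $D\setminus\{a,b\}$. We have
\[
a-y=\iota(b)-\iota(x)=\frac{w(x-b)}{(b-u)(x-u)},\qquad b-y=\iota(a)-\iota(x)=\frac{w(x-a)}{(a-u)(x-u)}.
\]
Dividing these, and arguing in the same way for $x'$ and $y'$, gives
\begin{equation}\label{eq:cross}
\frac{(a-x)(a-y)}{(b-x)(b-y)}\;=\;\frac{a-u}{b-u}\;=\;\frac{(a-x')(a-y')}{(b-x')(b-y')}.
\end{equation}
Since $a\ne b$, the tuple $(a,b,x,y,x',y')$ determines $u$ through (\ref{eq:cross}), and it then determines $w=(a-u)(b-u)$. So distinct pairs $(u,w)$ produce distinct tuples.

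It remains to count the tuples. Fix $b\in A$, write $\tilde t=1/(t-b)$, and let $B_b=\{\tilde t:t\in A\setminus\{b\}\}$. For $t\ne b$,
\[
\tilde t-\tilde a\;=\;\frac1{b-a}\cdot\frac{a-t}{b-t}.
\]
Thus (\ref{eq:cross}) implies $(\tilde x-\tilde a)(\tilde y-\tilde a)=(\tilde x'-\tilde a)(\tilde y'-\tilde a)\ne0$. The number of tuples is therefore at most $\sum_{b\in A}Q(B_b)$, which is $O(K^{14/3})$ by Claim~\ref{claim:Q}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
The pairs with $w=0$ or $\nu(u,w)\le3$ contribute $O(K^3)$ to $J(A)$. For the remaining pairs, Cauchy--Schwarz and Claim~\ref{claim:third} give
\[
\sum\nu^2\;\le\;\Bigl(\sum\nu\Bigr)^{1/2}\Bigl(\sum\nu^3\Bigr)^{1/2}\;=\;O\bigl(K^{3/2}\cdot K^{7/3}\bigr)\;=\;O(K^{23/6}).\qedhere
\]
\end{proof}

\end{document}
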